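\documentclass{article}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newenvironment{dfn}{\medskip\refstepcounter{thm}
\noindent{\bf Definition \thesection.\arabic{thm}\ }}{\medskip}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\it #1}:\ }{\hfill$\square$\medskip}
\newenvironment{remark}[1][Remark]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}

\def\eq#1{{\rm(\ref{#1})}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Gt{{\rm G}_2}
\def\w{\wedge}
\def\hk{\mathbin{\lrcorner}}
\def\cC{{\mathcal C}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}

\begin{document}

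\title{Desingularization of Coassociative 4-folds\\ which Cross along Circles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\large\bf Abstract}
\end{center}

\noindent Let $N$ be a compact immersed coassociative 4-fold, in a 7-manifold with a closed $\Gt$ structure, whose sheets cross transversely along circles. We prove that $N$ is a limit of embedded coassociative 4-folds if and only if the preimages of the circles satisfy a linear relation with positive coefficients in $H_1(N;\R)$. In fact we find \emph{all} coassociative integral cycles near $N$. They form a neighbourhood of the origin in the product of $\R^{b^2_+(N)}$ with a polyhedral cone, and each is obtained by replacing some of the circles by families of Lawlor necks. As an application, we show that a single compact manifold with holonomy $\Gt$ can contain embedded coassociative 4-folds of infinitely many topological types.

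\section{Introduction}

Coassociative 4-folds are the 4-dimensional calibrated submanifolds of $\Gt$ geometry \cite{HarLaw}. McLean \cite{McLean} showed that the compact ones move in smooth moduli spaces. These spaces need not be compact, and a basic problem is to describe their boundary. Which singular coassociative 4-folds are limits of smooth ones, and what does the space of all coassociative 4-folds look like near such a limit?

We answer both questions for the singularities which arise from general position. Two transverse 4-dimensional sheets in a 7-manifold meet in a curve, so these singularities are not isolated: they are circles of double points.

\subsection{Motivation}

Our starting point is Lotay's theorem \cite{Lotay1}. It removes an isolated conical singularity, whose link has $b^1=0$, by gluing in an asymptotically conical model of rate less than $-2$. In \cite{Lotay2} he allowed rates less than $-\frac12$, subject to a matching condition, and showed that the gluing map is a local diffeomorphism when the cone is stable. These results do not cover non-isolated singularities, and they do not say that every nearby coassociative 4-fold comes from gluing.

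Special Lagrangian submanifolds which cross at points were desingularized by Butscher \cite{Butscher}, Y.-I.~Lee \cite{YLee} and Joyce \cite{JoyceV}, using Lawlor's necks \cite{Lawlor}. Joyce's balancing condition \cite[\S9]{JoyceV} is the model for ours. Imagi \cite{Imagi} proved surjectivity of a gluing map for certain isolated special Lagrangian singularities. For associative 3-folds which cross at a point, see \cite{Bera}.

The idea of smoothing a coassociative double circle by a family of Lawlor necks is due to Kapouleas and Lotay, who announced noncompact examples in $\R^7$ with a circle symmetry; see \cite{LotayTalk,Galt}. Galt \cite{Galt} has reported progress towards a connected sum construction in the compact case. We know of no earlier existence theorem in the general compact case, and of no earlier converse.

Compact coassociative 4-folds in compact manifolds with holonomy $\Gt$ have been found as fixed sets of involutions \cite{Joyce}, as fibres \cite{Kovalev,Englebert} and inside resolved orbifold singularities \cite{Gutwein}. As far as we know, these constructions have given only finitely many topological types for any one metric.

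\subsection{Summary}

Background material is in \S\ref{s2}. In \S\ref{s3} we describe the local model and the topology of the smoothings. We write down approximate solutions in \S\ref{s4}, prove a perturbation theorem in \S\ref{s5} and obtain exact solutions in \S\ref{s6}. The point of the method is to measure the error by the $L^2$ norm of a \emph{primitive} of the restriction of $\varphi$. The linear estimate then has a universal constant, and no Fredholm theory on the necks is needed.

In \S\ref{s7} we study an arbitrary nearby cycle, using a maximum principle and a Liouville theorem. The size of a neck is a period of $\varphi$, so it is the same all the way round a circle. This forces each circle either to open completely or to survive. In \S\ref{s8} a covering argument shows that the periods are coordinates on the space of cycles, even when the necks have very different sizes. Applications are in \S\ref{s9}.

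To state the results, let $f:N\to M$ be a coassociative immersion of a compact 4-manifold. We say that $f$ has \emph{normal crossings} if it has no triple points and its sheets are transverse at each double point. The double points then form disjoint circles $\gamma_1,\ldots,\gamma_k$ in $M$. Each $\Gamma_i=f^{-1}(\gamma_i)$ is a pair of circles, and each of these is oriented as the intersection of its own sheet with the other sheet. Define
\begin{equation}\label{cone}
\cC=\Big\{a\in[0,\infty)^k\,:\,\sum_{i=1}^ka_i[\Gamma_i]=0\ \text{in}\ H_1(N;\R)\Big\}.
\end{equation}
For $I\subseteq\{1,\ldots,k\}$, let $N_I$ be the connected sum of $N$ with itself along the pairs of circles $\Gamma_i$, $i\in I$, as in Definition \ref{NI}.

\begin{thm}\label{main}
Let $M$ be a 7-manifold with a closed $\Gt$ structure, and let $f:N\to M$ be a compact coassociative immersion with normal crossings. There is a homeomorphism $T\mapsto\big(c(T),a(T)\big)$ from a neighbourhood of $f_*[N]$ in the space of coassociative integral cycles onto a neighbourhood of the origin in $\R^{b^2_+(N)}\times\cC$, taking $f_*[N]$ to the origin.

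If $I=\{i:a_i(T)>0\}$, then $T$ is the cycle defined by a coassociative immersion of $N_I$ with normal crossings. This immersion has one double circle near $\gamma_i$ for each $i\notin I$, and no others. The cycles with a given $I$ form an open subset of McLean's moduli space, on which the homeomorphism is a diffeomorphism onto its image.
\end{thm}

\begin{cor}\label{criterion}
The cycle $f_*[N]$ is a limit of compact embedded coassociative 4-folds if and only if $\sum a_i[\Gamma_i]=0$ in $H_1(N;\R)$ for some $a_1,\ldots,a_k>0$. It is then the limit of a smooth family $\{N'(t):t\in(0,\tau)\}$ of them as $t\to0$. The condition holds if $b^1(N)=0$. More generally, it holds if the Poincar\'e dual of $f_*[N]$ pulls back to zero in $H^3(N;\R)$.
\end{cor}

\begin{thm}\label{examples}
There is a compact simply connected 7-manifold, with a torsion-free $\Gt$ structure $\varphi$ of holonomy $\Gt$, for which the following hold.
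\begin{itemize}
\item[{\rm(a)}] For every $m\geq1$ there is a compact, connected, embedded coassociative 4-fold with $b^2_+\geq m^2$ and Euler characteristic at least $m$.
\item[{\rm(b)}] The space of coassociative cycles has an open subset homeomorphic to a closed half-space, whose interior points are embedded 4-folds and whose boundary points are singular along circles.
\item[{\rm(c)}] It also has a nonempty open subset in which every cycle is singular along circles.
\end{itemize}
The same holds for every closed $\Gt$ structure which is cohomologous and sufficiently $C^\infty$-close to $\varphi$.
\end{thm}

\noindent By (b), non-isolated singularities occur in real codimension one, and stably so. Conical singularities therefore do not suffice to compactify coassociative moduli spaces, even for generic $\varphi$ in a given cohomology class.

\begin{remark}[Notes]
\begin{itemize}\item[]
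\item[(a)] Compact manifolds have no boundary unless we say otherwise, and $N$ may be disconnected. Homology and cohomology have real coefficients.
\item[(b)] Besides classical results, we use one recent theorem: the classification by X.~Li and Z.~Wang \cite{LiWang} stated as Theorem \ref{LW}. It enters only through \S\ref{s7}, and the construction in \S\ref{s4}--\S\ref{s6} is independent of it.
\end{itemize}
\end{remark}

\section{Coassociative 4-folds and cycles}\label{s2}

\subsection{Basic definitions}

\begin{dfn}
A \emph{$\Gt$ structure} on a 7-manifold $M$ is a 3-form $\varphi$ which is equivalent at each point to
$$\varphi_0=dx_{123}+dx_{145}+dx_{167}+dx_{246}-dx_{257}-dx_{347}-dx_{356}.$$
It determines a metric $g$, an orientation and a 4-form $*\varphi$ of comass one. We always assume that $d\varphi=0$. An immersion $h:X\to M$ of a 4-manifold is \emph{coassociative} if $h^*\varphi=0$. We then orient $X$ so that $h^*(*\varphi)$ is its volume form.
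\end{dfn}

For any immersion $h$ and normal vector $v$, write $\jmath(v)=h^*(v\hk\varphi)$. If $h$ is coassociative, $\jmath$ is an isomorphism from the normal bundle to $\Lambda^2_+T^*X$, and
\begin{equation}\label{square}
\jmath(v)\w\jmath(v)=2|v|^2\vol_X.
\end{equation}
The proof of the next result \cite[\S4]{McLean} uses only that $d\varphi=0$, and applies to immersions.

\begin{thm}[McLean]\label{McL}
Near a compact coassociative immersion of $X$, the coassociative immersions modulo reparametrisation form a smooth manifold of dimension $b^2_+(X)$. Its tangent space is identified by $\jmath$ with the closed self-dual 2-forms.
\end{thm}

\subsection{Cycles}

\begin{dfn}
A \emph{coassociative cycle} is a locally integral 4-current $T$ with $\partial T=0$, whose oriented tangent plane $\vec T$ satisfies $*\varphi(\vec T)=1$ almost everywhere. In \S1, the \emph{space of coassociative cycles} consists of those supported in a fixed compact neighbourhood of $f(N)$, with the weak topology. If $M$ is compact we take this neighbourhood to be $M$.
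\end{dfn}

\begin{prop}\label{gmt}
{\rm(a)} A coassociative cycle has locally bounded generalised mean curvature $H$, given by
\begin{equation}\label{H}
g(H,v)=-(v\hk d{*\varphi})(\vec T).
\end{equation}

\noindent{\rm(b)} Suppose $\varphi_j\to\varphi$ smoothly on compact sets, and let $T_j$ be $\varphi_j$-coassociative cycles with locally bounded masses. Then their mass ratios are locally uniformly bounded, and a subsequence converges to a $\varphi$-coassociative cycle $T$. The mass measures and the supports converge as well. The convergence is smooth near each point where $T$ is a smooth submanifold of multiplicity one.
\end{prop}

\begin{proof}
The difference between mass and the integral of $*\varphi$ is nonnegative and vanishes on $T$. So its first variation vanishes, which is (a). The bound on mass ratios and the convergence of supports come from the monotonicity formula, and $T$ is given by the Federer--Fleming theorem \cite{Simon}. For compactly supported $\zeta\geq0$,
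$$\|T\|(\zeta)\leq\lim\|T_j\|(\zeta)=T(\zeta\,{*\varphi})\leq\|T\|(\zeta).$$
Hence $T$ is coassociative and the measures converge. The last statement follows from Allard's theorem \cite{Allard} and elliptic regularity for \eq{H}.
\end{proof}

\noindent In particular, mass is continuous on the space of coassociative cycles, so every point of this space has a compact metrizable neighbourhood.

We shall often compare submanifolds at a small length scale.

\begin{dfn}\label{close}
Let $t_j\to0$. Two sequences of immersions $h_j$, $h'_j$ are \emph{$t_j$-close} if the following holds in the metrics $t_j^{-2}g$. The second fundamental forms, and each of their derivatives, are uniformly bounded. After reparametrisation, $h'_j=\exp(v_j)$ for normal fields $v_j$ along $h_j$ with $\|v_j\|_{C^1}\to0$. Ignoring finitely many terms, this is an equivalence relation.
\end{dfn}

\section{Normal crossings and Lawlor necks}\label{s3}

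\subsection{Pairs of planes}

For each unit vector $e\in\R^7$ there are orthonormal coordinates $(s,z)\in\R\times\C^3$ with $e=\partial_s$ and
\begin{equation}\label{split}
\varphi_0=ds\w\omega+\im\Omega,\qquad *\varphi_0=ds\w\re\Omega+\tfrac12\omega\w\omega,
\end{equation}
where $\omega$ and $\Omega$ are the standard K\"ahler and holomorphic volume forms. A product $\R\times S$ is coassociative exactly when $S$ is special Lagrangian, that is, calibrated by $\re\Omega$.

\begin{lemma}\label{planes}
Let $(P^1,P^2)$ be an ordered pair of transverse coassociative planes. For exactly one unit vector $e\in P^1\cap P^2$, there are coordinates \eq{split} in which
$$P^1=\R\times\R^3\quad\text{and}\quad P^2=\R\times e^{i\Theta}\R^3,$$
with $\Theta$ a positive definite symmetric matrix of trace $\pi$. Exchanging the planes reverses $e$.
\end{lemma}

\begin{proof}
For either choice of $e$ we may use ${\rm SU}(3)$ to arrange that $P^1=\R\times\R^3$. A Lagrangian plane transverse to $\R^3$ is $e^{i\Theta}\R^3$ for a unique symmetric $\Theta$ with eigenvalues in $(0,\pi)$. If it is special Lagrangian, then $\tr\Theta$ is $\pi$ or $2\pi$. The coordinates $(-s,-\bar z)$ are adapted to $-e$, and passing to them replaces each eigenvalue $\theta$ by $\pi-\theta$. Exchanging the planes has the same effect.
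\end{proof}

\noindent The set of pairs in the lemma is connected. So the orientation $e$ of $P^1\cap P^2$ is the usual intersection orientation, up to a universal sign which does not affect \eq{cone}. We use the orientation $e$ from now on.

We also use oblique coordinates $x,y\in\R^3$ on $\C^3$, defined by
\begin{equation}\label{oblique}
z=x+e^{i\Theta}y,\qquad r=\max(|x|,|y|).
\end{equation}
Then $P^1=\{y=0\}$ is oriented by $ds\w dx_{123}$. Since $\det e^{i\Theta}=-1$, the plane $P^2=\{x=0\}$ is oriented by $-ds\w dy_{123}$. With $Z$ the Euler vector field on $\C^3$, put
$$\lambda=\tfrac12Z\hk\omega\quad\text{and}\quad\mu=\tfrac13Z\hk\im\Omega.$$

\subsection{Lawlor necks}

\begin{dfn}\label{neck}
For a positive definite symmetric $3\times3$ matrix $B$ with $\det B=1$, and $u\in\R$, let
\begin{gather*}
p(u)=u^{-2}\big(\det(B+u^2)-1\big),\qquad
\Theta_B(u)=\int_{-\infty}^u(B+v^2)^{-1}p(v)^{-1/2}\,dv,\\
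W(u)=e^{i\Theta_B(u)}(B+u^2)^{1/2}.
\end{gather*}
Lawlor \cite{Lawlor} (see also \cite[Example 6.11]{JoyceV}) showed that $(u,\sigma)\mapsto W(u)\sigma$ is a special Lagrangian embedding of $\R\times S^2$. He also showed that $B\mapsto\Theta=\Theta_B(\infty)$ is a bijection onto the positive definite matrices of trace $\pi$. (He works with diagonal matrices; the general case follows by equivariance under ${\rm O}(3)$.) We call the image $L_\Theta$ of the embedding the \emph{Lawlor neck}.
\end{dfn}

\begin{lemma}\label{necklemma}
\begin{itemize}\item[]
\item[{\rm(a)}] The matrix $B$ depends smoothly on $\Theta$.
\item[{\rm(b)}] In the coordinates \eq{oblique}, $L_\Theta$ is given by $x=A(-u)\sigma$, $y=A(u)\sigma$, where $A$ is a real matrix with
$$A(u)=O(|u|^{-2})\ \text{as}\ u\to-\infty,\qquad A(u)=u+O(u^{-1})\ \text{as}\ u\to+\infty.$$
The error bounds are locally uniform in $\Theta$, and are preserved by $u\partial_u$ and by derivatives in $\Theta$.
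\item[{\rm(c)}] On $L_\Theta$ we have $\lambda=\frac12p^{-1/2}du$ and $\mu=\frac13\varpi$, where $\varpi$ is the area form of $S^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) With $D=\det(B+\tau)$ we have $\Theta=\int_0^\infty(B+\tau)^{-1}(D-1)^{-1/2}d\tau$. Let $\dot B\neq0$ be tangent to $\{\det B=1\}$ and put $G=(B+\tau)^{-1/2}\dot B(B+\tau)^{-1/2}$. Then
$$\tr(\dot B\dot\Theta)=-\int_0^\infty\left(\frac{\tr G^2}{(D-1)^{1/2}}+\frac{D(\tr G)^2}{2(D-1)^{3/2}}\right)d\tau<0.$$
So Lawlor's bijection is an immersion between 5-manifolds, hence a diffeomorphism.

(b) We have $\Theta-\Theta_B(u)=\Theta_B(-u)$, and $\Theta_B(u)=O(|u|^{-3})$ as $u\to-\infty$. The claim holds with $A(u)=(B+u^2)^{1/2}\sin\Theta_B(u)(\sin\Theta)^{-1}$.

(c) Take $B$ diagonal, so that $z_l=W_l(u)\sigma_l$ and $\overline{W}_lW'_l=u+ip^{-1/2}$. This gives the formula for $\lambda=\frac12\im\sum\bar z_l\,dz_l$. It also gives
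$$Z\hk\Omega=\det W\,\big(\varpi+(u+ip^{-1/2})\,du\w\xi\big)\quad\text{on }L_\Theta,$$
with $\xi$ a real 1-form. Now $\det W=-up^{1/2}+i$. Indeed, the two sides have the same modulus, and both arguments vanish at $-\infty$ and have derivative $p^{-1/2}\tr(B+u^2)^{-1}$. Thus $\im\det W=1$ and $(u+ip^{-1/2})\det W$ is real.
\end{proof}

The following is a special case of \cite[Theorem 1.1]{LiWang}. The smooth exact case is due to Imagi, Joyce and Oliveira dos Santos \cite{IJS}, and the case of equal angles to J.~Lee \cite{JLee}.

\begin{thm}[Li--Wang]\label{LW}
Let $\Theta$ be positive definite with trace $\pi$. Let $S$ be a special Lagrangian integral cycle in $\C^3$ whose tangent cone at infinity, as a current and as a varifold, is the sum of $\R^3$ and $e^{i\Theta}\R^3$ with multiplicity one. Then $S$ is a translate of this pair of planes, or of $\tau L_\Theta$ for some $\tau>0$.
\end{thm}

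\subsection{Neighbourhoods of the double circles}\label{charts}

From here until the end of \S\ref{s8} we fix $f:N\to M$ as in Theorem \ref{main}. Write $T_0=f_*[N]$ and $\Gamma=\bigcup\Gamma_i$.

The two sheets cannot be exchanged on going round $\gamma_i$, since by Lemma \ref{planes} this would reverse the orientation of a circle. Order them, and parametrise $\gamma_i$ by arclength $s\in S^1$ with $\partial_s=e$. An oriented orthonormal frame for the normal bundle of $\gamma_i$ in the first sheet gives coordinates \eq{split} on each tangent space $T_{\gamma_i(s)}M$, and a smooth loop of matrices $\Theta(s)$.

By transversality there are coordinates $(s,x,y)$ near $\gamma_i$ in which the sheets are $\{y=0\}$ and $\{x=0\}$, and which induce the coordinates \eq{oblique} on these tangent spaces. Let $V_i(\rho)=\{r<\rho\}$. Fix $\rho$ so small that the sets $V_i(4\rho)$ are defined, are disjoint and meet $f(N)$ only in the two sheets. One more smallness condition on $\rho$ is imposed in Lemma \ref{max}. We write $\Omega_s$, $\lambda_s$, $\mu_s$, $p_s$ and $A_s$ for the objects associated with $\Theta(s)$, expressed in terms of $(x,y)$.

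\begin{lemma}\label{beta}
There is a 2-form $\beta$ on a neighbourhood of $f(N)$ with $d\beta=\varphi$ and $f^*\beta=0$. On $V_i(2\rho)$ it has the form
$$\beta=-ds\w\lambda_s+\mu_s+\beta',$$
where $\beta'$ is smooth, has coefficients $O(r^2)$ and restricts to zero on both sheets.
\end{lemma}

\begin{proof}
On $V_i(4\rho)$, apply the homotopy formula to the contraction $(s,\tau x,\tau y)$. The first two terms come from the values of $\varphi$ along $\gamma_i$. All three terms restrict to zero on the sheets, since the contraction preserves them. Away from the double circles, contracting a tubular neighbourhood gives another primitive which restricts to zero on $N$. On the overlap the difference of the two is closed and restricts to zero on $N$. By the homotopy formula it is $d\xi$, for a 1-form $\xi$ which restricts to zero on $N$. Patch the primitives by cutting off $\xi$ in $\{2\rho<r<3\rho\}$.
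\end{proof}

\subsection{Cohomology of {\boldmath$N_I$}}

\begin{dfn}\label{NI}
Let $N_0=N\setminus\bigcup_if^{-1}\big(V_i(\frac\rho2)\big)$. To form $N_I$, replace $f^{-1}\big(V_i(\frac\rho2)\big)$ by a \emph{neck} $S^1\times[-1,1]\times S^2$ for each $i\in I$. Attach $(s,-1,\sigma)$ to $(s,\frac\rho2\sigma,0)$, and $(s,1,\sigma)$ to $(s,0,\frac\rho2\sigma)$. Then $N_I$ is a compact oriented 4-manifold containing $N_0$.

Call $a\in\R^k$ \emph{balanced} if $\sum a_i[\Gamma_i]=0$. Let $\cK_I$ be the space of balanced vectors with $a_i=0$ for $i\notin I$. Let $\cC_I\subseteq\cK_I$ be the open convex cone on which $a_i>0$ for $i\in I$. Thus $\cC$ is the disjoint union of the $\cC_I$.
\end{dfn}

We regard $\varpi$ as a form on the punctured sheets by putting $\sigma=x/|x|$ or $y/|y|$.

\begin{lemma}\label{kappa}
A vector $a$ is balanced if and only if there is a closed 2-form $\kappa_a$ on $N\setminus\Gamma$ which equals $a_i\varpi$ on both punctured sheets in $V_i(2\rho)$, for each $i$. If $a\in\cK_I$, then $\kappa_a$ defines a smooth closed form on $N_I$, equal to $a_i\varpi$ on the necks.
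\end{lemma}

\begin{proof}
The second sheet is oriented by $-ds\w dy_{123}$ and its circle by $-\partial_s$. Hence, on both sheets, $\varpi$ has integral $4\pi$ over a positively oriented sphere linking $\Gamma_i$. It also generates $H^2$ of each punctured sheet. Now use the exact sequence
$$H^2(N\setminus\Gamma)\longrightarrow H^3(N,N\setminus\Gamma)\cong H_1(\Gamma)\longrightarrow H^3(N)\cong H_1(N),$$
whose first map is integration over the linking spheres.
\end{proof}

Let $n=b^2_+(N)$. Choose closed 2-forms $\eta_1,\ldots,\eta_n$ whose classes span a maximal positive subspace of $H^2(N)$. Since $H^2(S^1\times B^3)=0$, we may take them to vanish on each $f^{-1}\big(V_i(2\rho)\big)$. Let $S_i\subseteq N_0$ be the sphere $\{s=0,\,|x|=\rho,\,y=0\}$ near $\Gamma_i$. For a closed 2-form $\xi$ on $N_0$, define
$$\ell(\xi)=\left(\Big(\int\xi\w\eta_l\Big)_{l=1}^n,\ \Big(\frac3{4\pi}\int_{S_i}\xi\Big)_{i=1}^k\right).$$

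\begin{prop}\label{cohom}
The map $\ell$ sends $H^2(N_I)$ to $\R^n\times\cK_I$, and each class in its kernel has nonpositive square. Moreover, $b^2_+(N_I)=n+\dim\cK_I$.
\end{prop}

\begin{proof}
Every class on $N_I$ has a representative which is a constant multiple of $\varpi$ near each neck and vanishes near $\Gamma_i$ for $i\notin I$. By Lemma \ref{kappa}, the vectors of periods over the $S_i$ form exactly the space $\cK_I$. If $\ell(\xi)=0$, this representative vanishes on the necks, so it extends by zero to a closed form on $N$ with the same square. The extension is orthogonal to a maximal positive subspace, so its square is nonpositive. It follows that $b^2_+(N_I)\leq n+\dim\cK_I$.

The Poincar\'e duals of the $S_i$ span a subspace of $H^2(N_I)$ of dimension $\dim\cK_I$. This subspace is isotropic, since the spheres are disjoint and have trivial normal bundles. It lies in the orthogonal complement of the $[\eta_l]$, which is nondegenerate. That complement therefore has a positive subspace of dimension $\dim\cK_I$, which gives the reverse inequality.
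\end{proof}

\section{Desingularization: stage 1}\label{s4}

Fix $I\neq\emptyset$ and $a\in\cC_I$. For small $t>0$ and $i\in I$, let $t_i=a_i^{1/3}t$. Constants $C$ are independent of $t$.

\subsection{Constructing {\boldmath$h_t$}}

\begin{dfn}\label{ht}
The \emph{model neck} of size $\tau$ along $\gamma_i$ is
$$\cL_i(\tau)=\big\{\big(s,\tau A_s(-u)\sigma,\tau A_s(u)\sigma\big)\,:\,s\in S^1,\ u\in\R,\ \sigma\in S^2\big\}.$$
Let $\chi$ be a cut-off function on $\R$, equal to $1$ on $[-\frac\rho2,\frac\rho2]$ and supported in $(-\rho,\rho)$. Write $u_\pm=\max(\pm u,0)$. For $|u|\leq\rho/t_i$, and with $\chi=\chi(t_iu)$, put
$$h_t(s,u,\sigma)=\Big(s,\ t_i\big(\chi A_s(-u)+(1-\chi)u_-\big)\sigma,\ t_i\big(\chi A_s(u)+(1-\chi)u_+\big)\sigma\Big).$$
For $u\neq0$ we identify $(s,u,\sigma)$ with the point $(s,t_iu_-\sigma,t_iu_+\sigma)$ of $N$. Setting $h_t=f$ elsewhere gives an immersion $h_t:N_I\to M$. It converges smoothly to $f$ on compact subsets of $N\setminus\Gamma$.
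\end{dfn}

\begin{lemma}\label{bounded}
In the metric $t^{-2}g$, the second fundamental form of $h_t$ and each of its derivatives are uniformly bounded, and $\|t^{-3}h_t^*\varphi\|_{C^1}\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
Take any sequence $t\to0$ and any base points. By Lemma \ref{necklemma}(b), a subsequence of the rescaled immersions converges smoothly. If the base points lie in a neck with $u$ bounded, the limit is $\R\times a_i^{1/3}L_{\Theta(s)}$ for some $s$. Otherwise it is a tangent plane of $f$. Both limits are coassociative.
\end{proof}

\subsection{Estimating a primitive of {\boldmath$h_t^*\varphi$}}

The obvious primitive $h_t^*\beta$ is too large. Balancing allows us to subtract its leading part. With $\kappa_a$ as in Lemma \ref{kappa}, define
\begin{equation}\label{psi}
\psi_t=h_t^*\beta-\frac{t^3}3\kappa_a+\sum_{i\in I}\frac{t_i^2}2\chi(t_iu)\,p_s(u)^{-1/2}\,ds\w du.
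\end{equation}
Each term of the sum is closed, being a function of $(s,u)$ times $ds\w du$. Hence $d\psi_t=h_t^*\varphi$.

\begin{prop}\label{error}
The forms $t^{-3}\psi_t$ are bounded in $C^1$ on each compact subset of $N\setminus\Gamma$, and vanish near $\Gamma_i$ for $i\notin I$. On each neck, for $0<\delta\leq\frac\rho2$,
$$\int_{\{t_i|u|\leq\delta\}}|t^{-3}\psi_t|^2\leq C\delta.$$
\end{prop}

\begin{proof}
By symmetry we need only consider $u\leq0$. On a compact subset of the punctured first sheet, the $y$ component of $h_t$ is $O(t^3)$ with all derivatives. Since $f^*\beta=0$, so is $h_t^*\beta$. The same is true of the last term in \eq{psi}, because $p_s(u)^{-1/2}=O(u^{-2})$ and $|x|=t_i|u|$. The first sentence follows.

Now suppose $t_i|u|\leq\frac\rho2$, so that $\chi=1$, and let $\varrho=t_i(1+u^2)^{1/2}$. The induced metric is uniformly equivalent to $ds^2+t_i^2du^2+\varrho^2g_{S^2}$. By Lemma \ref{necklemma}(b), the components $z=(x,y)$ of $h_t$ satisfy
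$$|x|+|\partial_sx|+\varrho|dx|\leq C\varrho,\qquad|y|+|\partial_sy|+\varrho|dy|\leq Ct^3\varrho^{-2}.$$
By Lemma \ref{necklemma}(c),
$$h_t^*(ds\w\lambda_s)=\tfrac12t_i^2p_s^{-1/2}ds\w du,\qquad h_t^*\mu_s=\tfrac13t_i^3\varpi+ds\w\xi,$$
where $\xi=\frac13\im\Omega_s(z,\partial_sz,dz)$. Therefore $\psi_t=ds\w\xi+h_t^*\beta'$.

As $\im\Omega_s$ vanishes on the first sheet, each term of $\xi$ contains $y$, $\partial_sy$ or $dy$. So $|\xi|\leq Ct^3\varrho^{-1}$. By Lemma \ref{beta},
$$|h_t^*\beta'|\leq C\big(\varrho|y|+\varrho^2|dy|\big)\leq Ct^3\varrho^{-1}.$$
Thus $|t^{-3}\psi_t|^2\leq C\varrho^{-2}$. The volume element is comparable to $t_i\varrho^2\,ds\,du\,\varpi$, and the estimate follows.
\end{proof}

\section{The deformation map}\label{s5}

The results of this section apply to any closed $\Gt$ structure. Their constants do not depend on the volume or topology of the 4-manifold.

\begin{dfn}
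An immersion $h:X\to M$ of a compact oriented 4-manifold is \emph{$\Lambda$-bounded} if $h^*(*\varphi)>0$ and the following hold. The injectivity radius of $M$ is at least $1$ along $h(X)$. The second fundamental form of $h$ has $C^6$ norm at most $\Lambda$. So do $\varphi$ and the curvature of $g$, within distance $1$ of $h(X)$.
\end{dfn}

Let $v$ be a $C^1$-small normal field along such an $h$, and let $h_\tau=\exp(\tau v)$. Define a 2-form $Q(v)$ by
$$\jmath(v)+Q(v)=\int_0^1h_\tau^*\big(\partial_\tau h_\tau\hk\varphi\big)\,d\tau.$$
By the homotopy formula, the \emph{deformation map} $v\mapsto\exp(v)^*\varphi$ is given by
\begin{equation}\label{defmap}
\exp(v)^*\varphi=h^*\varphi+d\big(\jmath(v)+Q(v)\big).
\end{equation}
If $\varphi=d\beta$ along the homotopy, the same formula shows that
\begin{equation}\label{defbeta}
\exp(v)^*\beta-h^*\beta-\jmath(v)-Q(v)\quad\text{is exact.}
\end{equation}

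\begin{lemma}\label{Q}
Let $\|v\|=\|v\|_{L^2}+\|v\|_{C^{1,1/2}}$. There is a constant $C$, depending only on $\Lambda$, such that $|Q(v)|\leq C(|v|+|\nabla v|)|v|$ whenever $\|v\|_{C^1}\leq C^{-1}$, and
$$\|Q(v)-Q(v')\|_{L^2}+\|dQ(v)-dQ(v')\|_{C^{0,1/2}}\leq C\big(\|v\|+\|v'\|\big)\|v-v'\|$$
whenever $\|v\|,\|v'\|\leq C^{-1}$.
\end{lemma}

\begin{proof}
The vector $\partial_\tau h_\tau$ is the image of $v$ under the derivative of $\exp$. So $Q(v)=Q_1(v,\nabla v)v$, where $Q_1$ is a smooth bundle map with $Q_1(0,0)=0$. This gives the pointwise bound. It also gives
$$|Q(v)-Q(v')|\leq C\|v\|_{C^1}|v-v'|+C|v'|\,\|v-v'\|_{C^1},$$
which implies the $L^2$ bound. Next, $\exp(v)^*\varphi$ is a smooth function of $(v,\nabla v)$ with linear part $d\jmath(v)$. By \eq{defmap}, $dQ(v)$ is therefore a smooth function of $(v,\nabla v)$ which vanishes to second order at zero. This gives the H\"older bound. The derivatives of these bundle maps which we use are controlled by $\Lambda$. For $v\in C^{1,1/2}$, \eq{defmap} holds weakly, by approximation.
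\end{proof}

\begin{thm}\label{perturb}
For each $\Lambda$ there are $\epsilon_0,C>0$ with the following property. Let $h$ be $\Lambda$-bounded, and suppose that $h^*\varphi=d\psi$ with
$$\|\psi\|_{L^2}+\|d\psi\|_{C^{0,1/2}}\leq\epsilon\leq\epsilon_0.$$
Then there is a smooth normal field $v$ with $\|v\|\leq C\epsilon$ such that $\exp(v)$ is a coassociative immersion.
\end{thm}

\begin{proof}
If $\epsilon_0$ is small, the image of $\jmath$ is a rank 3 subbundle of $\Lambda^2T^*X$ on which the wedge product is positive definite. It is therefore the bundle of self-dual forms for a unique metric with the same volume form as $h^*g$ \cite[\S1.1.5]{DonKron}. This metric is a smooth function of the tangent plane. So it is uniformly equivalent to $h^*g$, with derivatives controlled by $\Lambda$. We use its Hodge star.

For a 2-form $\xi\in L^2$, let $\xi_c$ be its coexact part and put $G\xi=\xi_c+*\xi_c$. Then $G\xi$ is self-dual, $dG\xi=d\xi$ and $\|G\xi\|_{L^2}\leq2\|\xi\|_{L^2}$. Also $(d+d^*)G\xi=d\xi-*d\xi$. Balls in $X$ of a radius depending only on $\Lambda$ are graphs with controlled derivatives. The interior Schauder estimates on these balls give
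$$\|\jmath^{-1}G\xi\|\leq C\big(\|\xi\|_{L^2}+\|d\xi\|_{C^{0,1/2}}\big).$$
By Lemma \ref{Q}, if $\epsilon_0$ is small, the map $v\mapsto-\jmath^{-1}G\big(\psi+Q(v)\big)$ is a contraction of the ball $\|v\|\leq2C\epsilon$. By \eq{defmap}, its fixed point satisfies $\exp(v)^*\varphi=0$. The resulting immersion is a $C^{1,1/2}$ weak solution of \eq{H}, so $v$ is smooth.
\end{proof}

\begin{remark}
The auxiliary metric and the formula for $G$ are taken from \cite[\S2.2]{Lotay1}. Combining an $L^2$ bound on a primitive with local estimates follows Joyce's construction of $\Gt$ metrics \cite[Chapter 11]{Joyce}.
\end{remark}

\section{Desingularization: stage 2}\label{s6}

We wish to apply Theorem \ref{perturb} to $h_t$ and the $\Gt$ structure $t^{-3}\varphi$, whose metric is $t^{-2}g$. The $L^2$ norm of a 2-form on a 4-manifold is scale invariant, so we need $\|t^{-3}\psi_t\|_{L^2}$ to be small. Proposition \ref{error} shows only that it is bounded. However, it also shows that this norm does not concentrate on the necks. So we can make it small by a correction supported away from them.

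\begin{lemma}\label{dense}
The forms $\alpha+\kappa$, where $\alpha$ is self-dual, $\kappa$ is closed and both are smooth with compact support in $N\setminus\Gamma$, are dense in $L^2(\Lambda^2T^*N)$.
\end{lemma}

\begin{proof}
A smooth 2-form $\xi$ on $N$ is the sum of the self-dual form $G\xi$ and a closed form. We approximate the first by cutting it off near $\Gamma$. The second equals $d\xi'$ near $\Gamma$ for a smooth 1-form $\xi'$. Subtract $d(\chi_\delta\xi')$ from it, where $\chi_\delta=1$ near $\Gamma$, $\chi_\delta$ is supported within distance $\delta$ of $\Gamma$, and $|d\chi_\delta|\leq C/\delta$. Since $\Gamma$ has codimension 3, this term has $L^2$ norm $O(\delta^{1/2})$.
\end{proof}

\begin{thm}\label{exist}
Let $I\neq\emptyset$ and $a\in\cC_I$. Along some sequence $t\to0$ there are coassociative immersions $f_t:N_I\to M$ which are $t$-close to $h_t$. Their cycles converge to $T_0$, and
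\begin{equation}\label{fluxes}
\frac3{4\pi}\int_{S_i}f_t^*\beta=\big(a_i+o(1)\big)t^3\quad\text{for }i\in I.
\end{equation}
\end{thm}

\begin{proof}
By Proposition \ref{error}, along some sequence $t\to0$ the forms $t^{-3}\psi_t$ converge locally uniformly on $N\setminus\Gamma$ to a form $\psi_0\in L^2$. Given $\epsilon>0$, choose $\alpha$ and $\kappa$ as in Lemma \ref{dense} with $\|\psi_0+\alpha+\kappa\|_{L^2}<\epsilon/2$. Choose a vector field $V$ on $M$, compactly supported away from the double circles, with $f^*(V\hk\varphi)=\alpha$. Let $\Phi_\tau$ be its flow. Put $h'_t=\Phi_{t^3}\circ h_t$ and
$$\psi'_t=\psi_t+\int_0^{t^3}(\Phi_\tau\circ h_t)^*(V\hk\varphi)\,d\tau+t^3\kappa.$$
Then $d\psi'_t=(h'_t)^*\varphi$. The last two terms are supported in a fixed compact subset of $N\setminus\Gamma$, and $t^{-3}$ times their sum converges uniformly to $\alpha+\kappa$. Together with the integral estimate in Proposition \ref{error}, this gives
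$$\limsup\|t^{-3}\psi'_t\|_{L^2}\leq\|\psi_0+\alpha+\kappa\|_{L^2}<\epsilon/2.$$

The map $\Phi_{t^3}$ differs from the identity by $O(t^3)$ with all derivatives. By Lemma \ref{bounded}, for small $t$ the immersion $h'_t$ is $\Lambda$-bounded for $t^{-3}\varphi$, with $\Lambda$ independent of $\epsilon$. Moreover, $t^{-3}d\psi'_t\to0$ in $C^1$ for the rescaled metric. So, for small $t$ in our sequence, Theorem \ref{perturb} gives a coassociative normal graph over $h'_t$ whose rescaled $C^{1,1/2}$ norm is at most $C\epsilon$. Its higher derivatives are bounded by elliptic regularity. Letting $\epsilon\to0$ along a diagonal subsequence gives the $f_t$.

The cycles converge to $T_0$, because those of $h_t$ do and the volumes are bounded. Finally, $f_t^*\beta$ is closed and $S_i$ is homologous to the sphere $\{s=0,u=0\}$. In the rescaled coordinates near this sphere, $t^{-3}\beta$ converges to $-ds\w\lambda_0+\mu_0$. So \eq{fluxes} follows from Lemma \ref{necklemma}(c).
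\end{proof}

\section{Regularity of nearby cycles}\label{s7}

In the coordinates of \S\ref{charts}, equation \eq{H} for a graph $y=w(s,x)$ takes the form
\begin{equation}\label{graph}
g^{ab}\partial_a\partial_bw=F(s,x,w,\partial w).
\end{equation}
Here $g^{ab}$ is the inverse of the induced metric, $a$ and $b$ run over the coordinates $(s,x)$, and $F$ is smooth with $F(s,x,0,0)=0$. In flat space, with the coordinates \eq{oblique}, $F=0$. The equation makes sense for graphs which are not coassociative. Everything we say about it also applies to graphs $x=w(s,y)$.

The principal part of \eq{graph} acts on each component of $w$ separately. If $g^{ab}$ is close to $\delta^{ab}$, the $W^{2,p}$ estimates for the Laplacian apply to it by perturbation. These and the Schauder estimates bound all derivatives of $w$ in terms of $\sup|w|$. We refer to these bounds as \emph{interior estimates}.

\subsection{A Liouville theorem}

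\begin{thm}\label{liouville}
There is $c_0>0$ with the following property. Let $T$ be a coassociative cycle in $\R^7$ whose mass in unit balls is uniformly bounded. Use the coordinates \eq{oblique}. Suppose that in $\{r>1\}$, $T$ is the sum of two smooth graphs $y=w^1(s,x)$ and $x=w^2(s,y)$, each satisfying $|w|\leq c_0r^{-1/4}$ and $|\partial w|\leq c_0$. Then either $T=P^1+P^2$, or $T=\R\times\tau L_\Theta$ for some $\tau>0$.
\end{thm}

\begin{proof}
We first improve the decay of $w=w^1$; the same argument applies to $w^2$. The interior estimates give $|\partial w|\leq Cr^{-5/4}$, so $g^{ab}=\delta^{ab}+O(r^{-5/4})$. Hence
$$g^{ab}\partial_a\partial_b\big(r^{-1}-r^{-3/2}\big)=-\tfrac34r^{-7/2}+O(r^{-17/4})<0$$
for $r\geq R_0$, say. Let $w_l$ be a component of $w$. For some $C$ independent of $R$, the functions
$$\pm w_l-C\big(r^{-1}-r^{-3/2}\big)-c_0R^{-1/4}$$
are bounded subsolutions on $\R\times\{R_0\leq|x|\leq R\}$, and are nonpositive on its boundary. The function $s^2+R^2-|x|^2$ is a nonnegative proper supersolution there, so the maximum principle applies. Letting $R\to\infty$ gives $|w|\leq Cr^{-1}$, and then $|\partial w|\leq Cr^{-2}$.

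Since $\omega$ vanishes on both planes, $\lambda$ is a linear combination of the forms $x_l\,dy_m-y_m\,dx_l$. Its restriction to the tangent planes of $T$ therefore has norm at most $C(1+r)^{-1}$. The mass of $T$ in $B_{2R}\cap\{r\leq R_0\}$ is $O(R)$, so
\begin{equation}\label{lambda}
\int_{B_{2R}}\big|\lambda|_T\big|^2\,d\|T\|\leq CR^2\quad\text{for }R\geq1.
\end{equation}

Let $e^\perp$ be the component of $e=\partial_s$ normal to $T$. As $\omega=e\hk\varphi_0$, we have $\omega|_T=\jmath(e^\perp)$. Let $\zeta$ be a cut-off function, equal to $1$ on $B_R$ and supported in $B_{2R}$, with $|d\zeta|\leq2/R$. Using \eq{square}, $\omega=d\lambda$, $\partial T=0$ and \eq{lambda},
\begin{align*}
2\int\zeta^2|e^\perp|^2d\|T\|&=T(\zeta^2\omega\w\omega)=-2T(\zeta\,d\zeta\w\lambda\w\omega)\\
&\leq C\left(\int_{B_{2R}\setminus B_R}\zeta^2|e^\perp|^2d\|T\|\right)^{1/2}.
\end{align*}
This shows first that $\int|e^\perp|^2d\|T\|$ is finite. The right-hand side then tends to zero as $R\to\infty$, so $e^\perp=0$ almost everywhere.

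By Cartan's formula $T$ is invariant under translation along $e$. So $T=\R\times S$ for a special Lagrangian integral cycle $S$, to which Theorem \ref{LW} applies. The translation in that theorem is zero, since $w^1$ and $w^2$ both decay.
\end{proof}

\begin{remark}
Y.~Li \cite[\S2.5]{YLi} also uses translation invariance to extract a product of a line and a Lawlor neck, in the special Lagrangian setting.
\end{remark}

\subsection{A maximum principle}

Fix $C_0$ larger than the Lipschitz constant of $F$ in $(w,\partial w)$, for $|\partial w|\leq1$, on both sheets of every chart. Decreasing $\rho$ does not affect $C_0$.

\begin{lemma}\label{max}
The following holds if $\rho$ and $c_0$ are sufficiently small. Let $w$ be a $C^2$ function with values in $\R^3$, defined on an open subset of $S^1\times\{0<|x|<2\rho\}$. Suppose that
\begin{equation}\label{ineq}
|g^{ab}\partial_a\partial_bw|\leq C_0\big(|w|+|\partial w|\big),\qquad g^{ab}=\delta^{ab}+O(\rho+c_0).
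\end{equation}
Then $|x|^{1/2}|w|^2$ has no positive local maximum.
\end{lemma}

\begin{proof}
Write $\mathcal D=g^{ab}\partial_a\partial_b$ and $C_1=2C_0+C_0^2$. Then
$$\mathcal D|w|^2\geq|\partial w|^2-2C_0|w|\big(|w|+|\partial w|\big)\geq-C_1|w|^2.$$
The Euclidean Laplacian of $|x|^{-1/2}$ is $-\frac14|x|^{-5/2}$, so $\mathcal D|x|^{-1/2}\leq-\frac18|x|^{-5/2}$. At a local maximum with value $m>0$, the function $|w|^2-m|x|^{-1/2}$ has local maximum zero. At that point,
$$0\geq\mathcal D\big(|w|^2-m|x|^{-1/2}\big)\geq m|x|^{-1/2}\big(\tfrac18|x|^{-2}-C_1\big).$$
This is impossible if $32C_1\rho^2<1$.
\end{proof}

\noindent We fix $\rho$ and $c_0$ so that this lemma, Theorem \ref{liouville} and the interior estimates all apply.

\begin{cor}\label{dirichlet}
For boundary data which are small in $C^{2,1/2}$, the Dirichlet problem for \eq{graph} on $S^1\times\{|x|\leq\rho\}$ has a unique small solution in $C^{2,1/2}$. It depends smoothly on the data.
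\end{cor}

\begin{proof}
The linearisation at $w=0$ has index zero. An element $w$ of its kernel satisfies \eq{ineq}, and $|x|^{1/2}|w|^2$ vanishes both on the boundary and on $\{x=0\}$. So $w=0$ by Lemma \ref{max}, and the Implicit Function Theorem applies.
\end{proof}

\subsection{Cycles near {\boldmath$T_0$}}

\begin{dfn}\label{periods}
Let $T$ be a coassociative cycle sufficiently near $T_0$. By Proposition \ref{gmt}, outside a small neighbourhood of the double circles, $T$ is the graph of a small normal field $v_T$ along $f$. Define the \emph{periods} of $T$ and its \emph{height} by
$$\cP(T)=\big(c(T),a(T)\big)=\ell\big(\exp(v_T)^*\beta\big)\in\R^n\times\R^k,\qquad E(T)=\sup_{N_0}|v_T|.$$
Both are continuous in $T$ and vanish at $T_0$.

For each $i$, let $y=q^1(s,x)$ and $x=q^2(s,y)$ be the solutions in Corollary \ref{dirichlet} whose boundary values agree with $T$ on $\{r=\rho\}$. We call their graphs the \emph{reference sheets} of $T$. They need not be coassociative. By the interior estimates for $v_T$, the functions $q^1$ and $q^2$ are $O\big(E(T)\big)$ in every $C^m$. Extend them to radius $3\rho$ with the same bounds, and define \emph{adapted coordinates} by
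$$x'=x-q^2(s,y),\qquad y'=y-q^1(s,x),\qquad r'=\max(|x'|,|y'|).$$
\end{dfn}

By Stokes' theorem, $\frac{4\pi}3a_i(T)$ is the integral of $\varphi$ over any 3-chain in $V_i(2\rho)$ which is bounded by the copy of $S_i$ in $T$. Moving this sphere within the smooth part of $T$ does not change the integral.

\begin{prop}\label{structure}
Let $T_j\to T_0$ be coassociative cycles, and fix $i$. For large $j$ we have $a_i(T_j)\geq0$. Put $\tau_j=a_i(T_j)^{1/3}$.
\begin{itemize}
\item[{\rm(a)}] If $j$ is large and $\tau_j=0$, then in $V_i(\rho)$ the cycle $T_j$ is the sum of its two reference sheets.
\item[{\rm(b)}] Along any subsequence with $\tau_j>0$, the cycle $T_j$ is eventually an embedded submanifold of multiplicity one in $V_i(\rho)$. In $V_i(\frac{3\rho}4)$ it is $\tau_j$-close to the model neck $\cL_i(\tau_j)$, taken in adapted coordinates.
\end{itemize}
In both cases, $T_j\cap V_i(\rho)$ lies within distance $C\big(E(T_j)+\tau_j\big)$ of $f(N)$.
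\end{prop}

\begin{proof}
Let $\delta_j$ be the infimum of those $\delta>0$ with the following property: in $\{\delta<r'<2\rho\}$, the cycle $T_j$ is the sum of two smooth graphs $y'=w^1(s,x')$ and $x'=w^2(s,y')$, each satisfying $|w|\leq c_0r'$ and $|\partial w|\leq c_0$. By Proposition \ref{gmt}, $\delta_j\to0$.

\emph{Step 1: decay.} In adapted coordinates, $w^1$ solves an equation of the form \eq{graph}, whose right-hand side $F_j$ converges smoothly to $F$. The first reference sheet is a domain $D_j$ in $\{y'=0\}$. It solves the same equation, so $F_j(s,x',0,0)=0$ on $D_j$. Hence $w^1$ satisfies \eq{ineq} on $D_j\cap\{r'>\delta_j\}$ for large $j$. By construction, $w^1=0$ on $\partial D_j$. Apply Lemma \ref{max} on $D_j\cap\{r'\geq\delta\}$, and let $\delta$ decrease to $\delta_j$. The same argument applies to $w^2$, so over both reference sheets
\begin{equation}\label{decay}
|w|\leq c_0\,\delta_j^{5/4}(r')^{-1/4}\quad\text{for }r'>\delta_j.
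\end{equation}

\emph{Step 2: the case $\delta_j=0$.} By \eq{decay}, the difference in $V_i(\rho)$ between $T_j$ and the sum of its reference sheets is an integral 4-current supported on a curve. So it is zero. The copy of $S_i$ then bounds a ball in a coassociative sheet, and $a_i(T_j)=0$.

\emph{Step 3: the case $\delta_j>0$.} Pass to a subsequence on which $\delta_j>0$. Choose any points $s_j\in S^1$, and dilate the adapted coordinates by $\delta_j^{-1}$ about $(s_j,0,0)$. The mass ratios of $T_j$ are bounded. So along a further subsequence $s_j\to s$, and the dilated cycles converge to a coassociative cycle in flat $\R^7$. By \eq{decay} and the interior estimates, the convergence is smooth on $\{r>1\}$, and the limit satisfies the hypotheses of Theorem \ref{liouville}. It is therefore $\R\times\tau L_{\Theta(s)}$ for some $\tau\geq0$, where $\tau=0$ stands for the pair of planes.

Compute $a_i(T_j)$ using the sphere $\{s=s_j,\,|x'|=2\delta_j\}$ in the first graph. By Lemma \ref{necklemma}(c),
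\begin{equation}\label{size}
\delta_j^{-3}a_i(T_j)\to\tau^3.
\end{equation}
The left-hand side does not depend on the choice of $s_j$.

Suppose that $\delta_j^{-3}a_i(T_j)\to0$ along some subsequence. Then every limit taken along it, for every choice of $s_j$, is a pair of planes. By Proposition \ref{gmt} the convergence is smooth on $\{\frac14\leq r\leq2\}$, uniformly in $s_j$. For large $j$ the property defining $\delta_j$ then holds with $\delta=\delta_j/2$, which is a contradiction.

Since every subsequence has a further one satisfying \eq{size}, we deduce that $a_i(T_j)>0$ for large $j$, and that $\tau_j/\delta_j$ is bounded above and below. With Step 2, this proves (a).

\emph{Step 4: comparison with the model.} Now dilate by $\tau_j^{-1}$ instead. By \eq{size}, whenever $s_j\to s$ the limit is $\R\times L_{\Theta(s)}$. This is smooth with multiplicity one, so the convergence is smooth. The model necks have the same limit. Hence, for each $R$, statement (b) holds in $\{r'\leq R\tau_j\}$.

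In the rest of $V_i(\frac{3\rho}4)$, both $T_j$ and the model are graphs over the reference sheets. By \eq{decay}, the interior estimates and Lemma \ref{necklemma}(b), the graphing functions are $O(R^{-1/4})$ in every $C^m$ for the metric $\tau_j^{-2}g$. Letting $j\to\infty$ and then $R\to\infty$ proves (b). The final statement follows from \eq{decay} and the bounds on $q^1$ and $q^2$.
\end{proof}

\begin{cor}\label{nbd}
There is a compact neighbourhood $\cU$ of $T_0$ with the following property. Let $T\in\cU$ and $I=\{i:a_i(T)\neq0\}$. Then $a(T)\in\cC_I$, and $T$ is the cycle of a coassociative immersion $f_T:N_I\to M$ which extends $\exp(v_T)|_{N_0}$. For $i\notin I$, $T$ is the sum of its reference sheets in $V_i(\rho)$, and these cross transversely along one circle. There are no other multiple points.
\end{cor}

\begin{proof}
Otherwise the statement fails along a sequence $T_j\to T_0$, on which we may assume that $I$ is constant. Apply Proposition \ref{structure} for each $i$. The model neck joins the two sheets exactly as in Definition \ref{NI}, so for large $j$ we obtain $f_{T_j}$ as described, and $a_i(T_j)>0$ for $i\in I$. The form $f_{T_j}^*\beta$ is closed on $N_I$, so $a(T_j)\in\cK_I$ by Proposition \ref{cohom}. This is a contradiction.
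\end{proof}

\section{Desingularization: final stage}\label{s8}

Let $\cU_I$ be the set of $T$ in the interior of $\cU$ with $a(T)\in\cC_I$.

\begin{prop}\label{local}
Near each of its points $T$, the space $\cU_I$ coincides with McLean's moduli space of deformations of $f_T$. The map $\cP:\cU_I\to\R^n\times\cC_I$ is a local diffeomorphism.
\end{prop}

\begin{proof}
Small coassociative deformations of $f_T$ lie in $\cU_I$, since their periods vary continuously in $\R^n\times\cK_I$. Conversely, let $T_j\to T$ in $\cU_I$. The convergence is smooth away from the double circles of $T$, by Proposition \ref{gmt}. Near those circles it is smooth on each sheet, by Corollaries \ref{nbd} and \ref{dirichlet}. This proves the first statement.

We have $\cP(T)=\ell(f_T^*\beta)$. By \eq{defbeta} and Theorem \ref{McL}, the derivative of $\cP$ is the restriction of $\ell$ to the closed self-dual forms on $N_I$. A nonzero form of this kind has positive square. So, by Proposition \ref{cohom}, the derivative is an injective map between spaces of the same dimension.
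\end{proof}

\begin{prop}\label{unique}
Let $I\neq\emptyset$, $a\in\cC_I$ and $t_j\to0$. Suppose that coassociative cycles $T_j$ and $T'_j$ converge to $T_0$, and that $\cP(T_j)=\cP(T'_j)=(0,t_j^3a)$. Then $T_j=T'_j$ for large $j$.
\end{prop}

\begin{proof}
We first show that $E_j=E(T_j)$ is $o(t_j)$. If not, pass to a subsequence on which $t_j\leq CE_j$. The fields $v_{T_j}/E_j$ are defined on sets which exhaust $N\setminus\Gamma$. By the last statement of Proposition \ref{structure}, on each compact subset they are eventually bounded by a constant independent of the subset. By interior estimates, a subsequence converges smoothly on compact subsets to a bounded normal field $v$ with $\sup_{N_0}|v|=1$.

By \eq{defmap}, $\jmath(v)$ is closed on $N\setminus\Gamma$. It is bounded and $\Gamma$ has codimension 3, so it is weakly closed on $N$. Being self-dual, it is harmonic and smooth. By \eq{defbeta} and the assumption $c(T_j)=0$, its class is orthogonal to every $[\eta_l]$. Its square is therefore nonpositive, so $v=0$ by \eq{square}. This is a contradiction.

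Thus $E_j=o(t_j)$, and the adapted coordinates differ from the original ones by $o(t_j)$. Proposition \ref{structure} now shows that $f_{T_j}$ is $t_j$-close to the immersion $h_{t_j}$ of Definition \ref{ht}. The same is true of $f_{T'_j}$, so the two are $t_j$-close to each other.

Work with the $\Gt$ structure $t_j^{-3}\varphi$. After a reparametrisation, $f_{T'_j}=\exp(v_j)$ for a normal field $v_j$ along $f_{T_j}$ with $\|v_j\|_{C^1}\to0$. The reparametrisation is near the identity on $N_0$, so it does not change the periods. By \eq{defmap} the form $\xi_j=\jmath(v_j)+Q(v_j)$ is closed, and by \eq{defbeta} it satisfies $\ell(\xi_j)=0$. Proposition \ref{cohom}, \eq{square} and the pointwise bound in Lemma \ref{Q} give
$$0\geq\int_{N_I}\xi_j\w\xi_j\geq\big(2-o(1)\big)\int_{N_I}|v_j|^2.$$
Hence $v_j=0$ for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{local} with $I=\emptyset$, the cycle $T_0$ is an isolated zero of $\cP$. Shrink $\cU$ so that it is the only zero. The image under $\cP$ of the frontier of $\cU$ is compact, so it misses some open ball $O$ about $0$ in $\R^n\times\R^k$. Hence $\mathcal N=\cU\cap\cP^{-1}(O)$ is an open neighbourhood of $T_0$, and
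\begin{equation}\label{proper}
\cP:\mathcal N\longrightarrow O\cap(\R^n\times\cC)
\end{equation}
is proper.

Suppose $\cC_I\neq\emptyset$. Over the convex set $O\cap(\R^n\times\cC_I)$, the map \eq{proper} is a proper local diffeomorphism by Proposition \ref{local}. Every point of this set therefore has the same finite number $d_I$ of preimages. Clearly $d_\emptyset=1$.

Let $I\neq\emptyset$ and $a\in\cC_I$. The cycles given by Theorem \ref{exist} eventually lie in $\mathcal N$. They have $a_i>0$ for $i\in I$ by \eq{fluxes}, and $a_i=0$ for $i\notin I$ because $S_i$ then bounds in $N_I$. So $d_I\geq1$. Any preimages of $(0,t^3a)$ converge to $T_0$ as $t\to0$, by properness. So $d_I\leq1$ by Proposition \ref{unique}.

Thus \eq{proper} is a proper continuous bijection, and hence a homeomorphism. The remaining statements are Corollary \ref{nbd} and Proposition \ref{local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{criterion}]
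By Theorem \ref{main}, a cycle $T$ near $T_0$ is an embedded 4-fold exactly when every $a_i(T)$ is positive. This gives the criterion, and we may take $N'(t)=\cP^{-1}(0,t^3a)$.

For the last statement, push $f$ off itself along a small generic normal field, to get an immersion $f'$. The preimage of $f(N)$ under $f'$ is dual to the pullback of the Poincar\'e dual of $f_*[N]$. It consists of a copy of $\Gamma$ and the zero set of the field. The zero set is dual to the Euler class of the normal bundle, which vanishes over $\R$ since the rank is odd. So if the pullback is zero, then $(1,\ldots,1)$ is balanced.
\end{proof}

\section{Applications}\label{s9}

\subsection{Connected sums and doubles}

\begin{cor}\label{sums}
Let $X_1$ and $X_2$ be compact, connected, embedded coassociative 4-folds with nonempty transverse intersection. Suppose that $b^1(X_1)=b^1(X_2)=0$, or that $X_1$ and $X_2$ are homologous. Then $X_1+X_2$ is a limit of connected embedded coassociative 4-folds, diffeomorphic to the connected sum of $X_1$ and $X_2$ along $X_1\cap X_2$.
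\end{cor}

\begin{proof}
Apply Corollary \ref{criterion} to $X_1\sqcup X_2$. In the second case, the common Poincar\'e dual of $X_1$ and $X_2$ restricts on each of them to the real Euler class of the normal bundle, which is zero.
\end{proof}

The next result needs only one coassociative 4-fold as input. The idea of smoothing such a pair has circulated in connection with the project of Kapouleas and Lotay, and we claim no priority for it.

\begin{cor}
Let $X$ be a compact, connected, embedded coassociative 4-fold. Suppose that it has a closed self-dual 2-form $\alpha$ which is transverse to the zero section and vanishes somewhere. Then $2[X]$ is a limit of connected embedded coassociative 4-folds, diffeomorphic to a connected sum of two copies of $X$ along $\alpha^{-1}(0)$.
\end{cor}

\begin{proof}
By Theorem \ref{McL} there are coassociative graphs $X_\epsilon$ of normal fields $\epsilon\jmath^{-1}(\alpha)+O(\epsilon^2)$. For small $\epsilon\neq0$, $X_\epsilon$ meets $X$ transversely in a small perturbation of $\alpha^{-1}(0)$. Apply Corollary \ref{sums} and let $\epsilon\to0$.
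\end{proof}

\subsection{A compact manifold with holonomy {\boldmath$\Gt$}}

Let $T^7=\R^7/\Z^7$, with the form $\varphi_0$. Let $\Delta\cong\Z_2^3$ be the group generated by
\begin{align*}
g_1(x)&=(x_1,x_2,x_3,-x_4,-x_5,-x_6,-x_7),\\
g_2(x)&=(x_1,-x_2,-x_3,x_4,x_5,\tfrac12-x_6,-x_7),\\
g_3(x)&=(-x_1,x_2,-x_3,x_4,\tfrac12-x_5,x_6,\tfrac12-x_7).
\end{align*}
Joyce \cite[Chapter 11 and \S12.2]{Joyce} resolves $T^7/\Delta$ to obtain a compact simply connected manifold $M$, with a family of torsion-free $\Gt$ structures $\varphi_\tau$ of holonomy $\Gt$. Let $U$ be a relatively compact open subset of the regular part of $T^7/\Delta$. The resolution can be performed away from $\bar U$. Then $\varphi_\tau-\varphi_0$ is exact near $\bar U$ and tends to zero uniformly there as $\tau\to0$. The metrics are Ricci-flat and the forms are parallel. So, by the theory of harmonic coordinates \cite{Anderson}, we may assume that the convergence on $U$ is smooth, after pulling back by embeddings which tend to the inclusion.

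\begin{lemma}\label{flat}
The regular part of $T^7/\Delta$ contains compact, connected, embedded coassociative 4-folds $K$, $X$ and $X'$ with the following properties.
\begin{itemize}
\item[{\rm(i)}] $X$ and $X'$ each have nonempty transverse intersection with $K$.
\item[{\rm(ii)}] $X\cap K$ is null-homologous in $X$ and in $K$.
\item[{\rm(iii)}] The components of $X'\cap K$ all represent the same nonzero class in $H_1(X')$.
\item[{\rm(iv)}] $K$ is a torus, $X$ has positive Euler characteristic, and both have nowhere vanishing closed self-dual 2-forms.
\end{itemize}
\end{lemma}

\begin{proof}
The fibres of $(x_3,x_5,x_6):T^7\to T^3$ are coassociative, and $\Delta$ acts effectively on the base. Let $K$ be the image of the fibre over a point with trivial stabiliser.

The stabiliser in $\Delta$ of $T^6=\{x_7=\frac18\}$ is generated by $g_1g_2$, which acts freely. Let $Y=T^6/\langle g_1g_2\rangle$. By \eq{split} with $e=\partial_7$, this is a K\"ahler 3-fold with $\omega=dx_{16}-dx_{25}-dx_{34}$, and complex surfaces in $Y$ are coassociative. The torus $K$ meets $Y$ transversely, in a nonempty Lagrangian submanifold.

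As $[\omega]$ is rational, Kodaira's theorem gives a projective embedding of $Y$ whose hyperplane class is a multiple of $[\omega]$. By the theorems of Bertini and Sard, almost every hyperplane section is smooth, connected and transverse to $K\cap Y$. A generic complex 2-plane in $\C^3$ is transverse to a given Lagrangian plane. So the hyperplanes which meet $K\cap Y$ transversely at some point form a nonempty open set. We may therefore choose a smooth connected section $X$ satisfying (i).

For (ii) it is enough to work in $T^7$. Let $\tilde X\subseteq T^6$ be the double cover of $X$, and let $\tilde K$ be any component of the preimage of $K$. Their Poincar\'e duals are multiples of $\omega\w dx_7$ and $dx_{356}$ respectively. The first form restricts to zero on $\tilde K$. Since $dx_{356}\w\omega=0$, we have $\int_{\tilde X}dx_{356}\w\xi=0$ for all $\xi\in H^1(T^6)$. By the Lefschetz theorem $H^1(\tilde X)=H^1(T^6)$, so $dx_{356}$ is exact on $\tilde X$. This proves (ii).

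The surface $\tilde X$ is an ample divisor in an abelian 3-fold, so its Euler characteristic is $[\tilde X]^3>0$. The forms $\omega|_X$ and $(\partial_3\hk\varphi_0)|_K$ complete the proof of (iv).

Finally, the complex torus $\{x_3=x_2+\frac14,\ x_4=x_5\}\subseteq T^6$ is disjoint from its image under $g_1g_2$. Let $X'$ be its image in $Y$. The torus meets each $\tilde K$ transversely in a circle parallel to the $x_1$ axis. The $\tilde K$ are parallel and equally oriented, so the same is true of these circles. This gives (i) and (iii) for $X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
Choose $U$ to contain $K$, $X$ and $X'$. The restrictions of $\varphi_\tau$ to these 4-folds are exact and tend to zero smoothly. After a fixed rescaling, Theorem \ref{perturb} deforms them to $\varphi_\tau$-coassociative 4-folds, which converge smoothly to the original ones as $\tau\to0$. Properties (i)--(iv) persist for small $\tau$. For (iv), this is because the space of closed self-dual forms varies continuously with the metric. Fix one such $\tau$, put $\varphi=\varphi_\tau$, and keep the names $K$, $X$ and $X'$.

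(a) By (iv) and Theorem \ref{McL}, each of $X$ and $K$ lies in a one-parameter family of pairwise disjoint coassociative 4-folds. Choose distinct members $X_1,\ldots,X_m$ and $K_1,\ldots,K_m$, close enough to $X$ and $K$ that each pair $(X_p,K_q)$ satisfies (i) and (ii). Their disjoint union $N$ is immersed with normal crossings.

For each pair $(p,q)$, give weight $1$ to the circles of $X_p\cap K_q$ and weight $0$ to the others. By (ii) these are $m^2$ linearly independent balanced vectors, and their sum is $(1,\ldots,1)$. Corollary \ref{criterion} gives an embedded coassociative smoothing of $N$, which is connected by (i). It has $b^2_+\geq m^2$ by Proposition \ref{cohom}. Connected sum along circles preserves the Euler characteristic, so the Euler characteristic of the smoothing is $m$ times that of $X$.

(b) For $N=X\sqcup K$, the polyhedral cone $\cC$ contains a strictly positive vector and contains no line. So its relative interior consists of its strictly positive vectors, and it has a face of codimension one. Apply Theorem \ref{main} near a small point in the relative interior of that face.

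(c) For $N=X'\sqcup K$, property (iii) gives $\cC=\{0\}$. By Theorem \ref{main}, every nearby cycle retains all of the double circles.

If $\varphi'$ is closed, cohomologous to $\varphi$ and sufficiently close to it, then Theorem \ref{perturb} again deforms $K$, $X$ and $X'$, preserving (i)--(iv). The arguments above use nothing else, so they apply to $\varphi'$.
\end{proof}

\end{document}
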